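\documentclass[aps,pre,preprint]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Critical Velocity and Resonance Windows for NLS Solitons in Trapezoidal Potential Wells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The scattering of a slow nonlinear Schr\"odinger (NLS) soliton by a trapezoidal well is solved in the limit of a small slope of the walls, at a fixed small depth. The critical velocity is obtained as an explicit oscillating function of the width of the well. It is proved for the full NLS equation that faster solitons escape to infinity, with an explicit final velocity, and that slower ones remain trapped for all time. This gives arbitrarily many alternating windows of transmission and capture, together with their period, their positions and the law by which they close.
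\end{abstract}

\maketitle

A soliton in a weak external field moves almost like a classical particle. Unlike a particle it can radiate, and when it is slow a small loss of energy decides whether it leaves an attractive defect (see the review \cite{KM}). If the loss depends on a phase, escape and capture alternate as a parameter is varied.

The best known example is the sequence of two-bounce windows in kink-antikink collisions \cite{CSW}. These windows, and the capture of NLS solitons by point defects, have been analyzed in models with a few collective coordinates \cite{GH,GHW}. Formal perturbation theory gives the radiation emitted at impurities, including the interference between two of them \cite{KKC}, and capture thresholds are commonly estimated by equating the radiated and kinetic energies \cite{KM}. Both ideas are used below.

Rigorous results for NLS solitons cover Newtonian motion over long but finite times \cite{FGJS,HZ}, fast solitons \cite{fast}, slowly varying nonlinearities \cite{Mun}, solitons which start near the bottom of a well \cite{GS} or interact weakly with a potential \cite{weak}, and reflection from the vertex of a graph \cite{CN}. They do not determine a threshold for radiative capture.

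Extended defects have been studied mainly by simulations and reduced models \cite{FG,SPK,ST,EB}. Stoychev, Primatarowa and Kamburova \cite{SPK} found numerically that transmission and trapping alternate periodically with the width of a rectangular or trapezoidal well. They attributed this to radiation which is excited at one boundary and reabsorbed at the other. We know of no proof that such windows exist and no formula for their boundaries. In the present work both are given for trapezoidal wells with gentle walls. The main difficulty is that an energy balance does not prove capture, since the equation is conservative and the radiation could return its energy to the soliton. We show that enough of it leaves for good.

The model is
\begin{equation}\label{nls}
i\alpha_t+\alpha_{xx}+2|\alpha|^2\alpha=V(x)\alpha ,\qquad
V(x)=-\min\{D,\,h(b-|x|)_+\},\qquad b=\frac N2+\frac Dh ,
\end{equation}
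where $x_+=\max(x,0)$. The well has depth $D$, a floor of width $N$ and walls of slope $h$. Lengths are measured in soliton widths. The initial condition is
\begin{equation}\label{init}
\alpha=Q(x-x_0)e^{ivx/2},\qquad Q=\sech ,\qquad v=h\nu,\qquad x_0\le -b-\ln(1/h).
\end{equation}
We write $\langle f,g\rangle=\int\bar fg$, and $\|\cdot\|$, $\|\cdot\|_1$ for the $L^2$ and $H^1$ norms. A hat denotes the unitary Fourier transform. Positive constants $c,C$ do not depend on $h$ or $x_0$, and $o(1)$ refers to $h\to0$.

The solution is global and remains in $H^2$, with $x\alpha\in L^2$. The densities $\rho=|\alpha|^2$ and $j=\Im(\bar\alpha\alpha_x)$ obey
\begin{equation}\label{cons}
\rho_t+2j_x=0,\qquad j_t+(2|\alpha_x|^2-\rho^2-\tfrac12\rho_{xx})_x=-V'\rho .
\end{equation}
Thus $\int\rho=2$, and the momentum $P=\int j$ satisfies $\dot P=-\int V'\rho$. The internal energy and the effective potential are
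\[
W=\int(|\alpha_x|^2-\rho^2)\,dx-\frac{P^2}2+\frac23,\qquad U(X)=\int V(X+y)Q^2(y)\,dy ,
\]
and conservation of energy reads
\begin{equation}\label{en}
W+\frac{P^2}{2}+\int V\rho\,dx=E_0\equiv\frac{v^2}2+U(x_0)=\frac{v^2}2+O(h^3).
\end{equation}

We use the stability theory of the soliton \cite{stab} in the following form. For $w=w_1+iw_2$ let
\[
\mathcal B(w)=\langle w_1,L_+w_1\rangle+\langle w_2,L_-w_2\rangle,\qquad
L_+=-\partial_y^2+1-6Q^2,\quad L_-=-\partial_y^2+1-2Q^2 .
\]
Then
\begin{equation}\label{coer}
\mathcal B(w)\ge c\|w\|_1^2-C\left(\langle Q,w_1\rangle^2+\langle yQ,w_1\rangle^2+\langle Q,w_2\rangle^2\right).
\end{equation}
Moreover, while $W$ is below an absolute constant there are $C^1$ functions $X(t)$, $\theta(t)$ such that
\begin{equation}\label{dec}
\alpha=e^{i\theta+iPy/2}\,[Q(y)+w(y,t)],\qquad y=x-X,\qquad \langle yQ,w_1\rangle=\langle Q,w_2\rangle=0,
\end{equation}
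and $\omega=\|w\|_1$ satisfies $c\omega^2\le W=\mathcal B(w)+O(\omega^3)$. Since $Q+w$ has the norm of $Q$ and zero momentum, $\langle Q,w_1\rangle$ and $\langle Q',w_2\rangle$ are $O(\omega^2)$. By (\ref{en}), $W\le 2D+v^2/2$. For small $D$ the soliton therefore keeps its identity, and its position $X(t)$ is defined for all time.

Let $u=2\sqrt D$, which is the limiting speed on the floor, and $\Omega=1+k^2$. Define
\begin{equation}\label{vc}
\nu_c^2(N)=\frac{\pi}{D}\int_{-\infty}^\infty\varpi(k)\cos^2\frac{\Omega N}{2u}\,dk,\qquad
\varpi(k)=\frac{\Omega+uk}{\Omega^2}\,\sech^2\frac{\pi(\Omega+uk)}{2u}.
\end{equation}
The main result is the following.

{\it There is an absolute constant $D_0>0$ with this property. Let $0<D\le D_0$, and let $(N,\nu)$ range over a compact set on which $N\ge0$, $\nu>0$ and $\nu\ne\nu_c(N)$. Then for all sufficiently small $h$, uniformly in $N$, $\nu$ and $x_0$:

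(i) If $\nu>\nu_c(N)$, the soliton is transmitted. Its position increases to $+\infty$, $\omega=O(h)$ for all time, and whenever $X\ge b+\ln(1/h)$,
\begin{equation}\label{vf}
\dot X=h\sqrt{\nu^2-\nu_c^2(N)}+o(h).
\end{equation}

(ii) If $\nu<\nu_c(N)$, the soliton is captured. It enters the well, and $|X(t)|<b+\ln(1/h)$ at all later times.}

The windows follow directly. The method of stationary phase gives, for $N\to\infty$,
\begin{equation}\label{osc}
\nu_c^2(N)=\nu_\infty^2+\frac{\pi}{2D}\sech^2\frac{\pi}{2u}\,\sqrt{\frac{\pi u}{N}}\,
\cos\left(\frac Nu+\frac\pi4\right)+O(N^{-3/2}),\qquad
\nu_\infty^2=\frac{\pi}{2D}\int\varpi\,dk .
\end{equation}
At $N_n=\pi u(n-\frac14)$ with large $n$, the difference $\nu_c-\nu_\infty$ has the sign $(-1)^n$. Take any finite number of these points. If $\nu$ is close enough to $\nu_\infty$ and $h$ is small, each point with odd $n$ lies in an interval of transmission and each point with even $n$ in an interval of permanent capture.

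The mechanism is simple. A linear potential accelerates a soliton without radiation \cite{CL}, so that only the four corners of the well matter. The upper corners are passed adiabatically. The lower ones emit two interfering waves of amplitude $O(h)$. In the proof we first control the motion of the soliton, then compute and follow the emitted waves, and finally show that they do not come back. It suffices to treat a subsequence of an arbitrary sequence $h\to0$ along which $N$ and $\nu$ converge, so we pass to subsequences freely.

We begin with the equations of motion. Substitution of (\ref{dec}) in (\ref{nls}) gives
\begin{equation}\label{weq}
iw_t-L_+w_1-iL_-w_2=F\,(Q+w)+i(\dot X-P)(Q+w)_y+O(Q|w|^2+|w|^3),
\end{equation}
where $F=V(X+y)-V(X)+\dot Py/2+a$ and $a=\dot\theta-P\dot X/2+P^2/4-1+V(X)$. We project the real part on $Q$ and the imaginary part on $yQ$. Using $L_-(yQ)=-2Q'$ and $|\dot P|\le2h$, we find
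\begin{equation}\label{mod}
|a|\le C(h+\omega),\qquad |\dot X-P|\le C\omega(h+\omega).
\end{equation}

Over long times a better measure of the velocity is supplied by the Zakharov--Shabat problem $\psi_1'=-i\zeta\psi_1+\alpha\psi_2$, $\psi_2'=i\zeta\psi_2-\bar\alpha\psi_1$. Its eigenvalues are conserved by the unperturbed equation, and a simple eigenvalue has the variation \cite{ZS}
\[
\delta\zeta=-i\int(\psi_2^2\,\delta\alpha+\psi_1^2\,\delta\bar\alpha)\,dx\Big/\,2\!\int\psi_1\psi_2\,dx .
\]
Since $(\psi_1\psi_2)'=\alpha\psi_2^2-\bar\alpha\psi_1^2$, Eq.~(\ref{nls}) gives exactly $2\dot\zeta=\int V'\psi_1\psi_2/\int\psi_1\psi_2$. For $\alpha=Q$ there is a simple eigenvalue $i/2$ with $\psi=(e^{-y/2}Q,-e^{y/2}Q)$. It remains isolated in the space with weight $\cosh^{1/4}y$. Regular perturbation theory then gives, for the potential $Q+w$,
\[
\zeta=\tfrac i2+\tfrac i2\langle Q,w_1\rangle+\tfrac12\langle Q',w_2\rangle+O(\omega^2)=\tfrac i2+O(\omega^2),\qquad
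\frac{2\psi_1\psi_2}{\int\psi_1\psi_2}=Q^2+O(\omega e^{-|y|/2}).
\]
The last error has zero integral, so it contributes to $\dot\zeta$ only through $V'(X+y)-V'(X)$. The phase factor in (\ref{dec}) shifts $\zeta$ by $-P/4$. Hence $p=-4\Re\zeta$ satisfies
\begin{equation}\label{p}
p=P+O(\omega^2),\qquad \dot p=-U'(X)+O(h\omega\lambda).
\end{equation}
Here and below $\lambda=e^{-\Delta/2}$, where $\Delta$ is the distance from $X$ to the nearest corner. We call $E_s=p^2/2+U(X)$ the energy of the soliton. Initially $E_s=E_0$.

Consider first the outer region $|X|\ge X_*\equiv b+\frac18\ln(1/h)$. There $\lambda=o(1)$, and both $-U$ and $U'\sgn X$ are comparable to $h\lambda^4$. We take $D_0$ so small that $W+\int V|w|^2\ge c\omega^2$ and that (\ref{coer}) also holds for $\mathcal H(w)=\mathcal B(w)+\int V|w|^2$. Then (\ref{en}) shows that $P$ and $\omega$ are $o(1)$, and that
\begin{equation}\label{bal}
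E_0-E_s=\mathcal H(w)+O(h\omega\lambda)+o(\omega^2),\qquad c\omega^2\le E_0-E_s+Ch^2\lambda^2 .
\end{equation}
Suppose that the soliton starts in this region, or enters it, with $ch^2\le|E_s|\le Ch^2$. As long as it stays there and $E_s$ has changed by less than half, we have $\omega=O(h)$, and by (\ref{mod}) and (\ref{p}),
\[
\dot X=p+O(h^2),\qquad |\dot E_s|\le Ch^2(\lambda|p|+|U'|).
\]

If $E_s>0$, then $|p|\ge c(h+|U|^{1/2})$. The motion is monotonic and $|dE_s/dX|\le Ch^2\lambda$. Thus $E_s$ changes only by $o(h^2)$, however long the motion lasts, and an outgoing soliton escapes. For the incoming soliton we get $|E_s-E_0|\le Ch^2\lambda$, and so
\begin{equation}\label{in}
\omega^2\le Ch^2\lambda ,\qquad \dot X\ge ch .
\end{equation}
It reaches $-X_*$ with $\omega=o(h)$. From now on this moment is $t=0$.

If $E_s<0$, then $|U|\ge ch^2$. Hence $|X|\le b+\frac12\ln(1/h)+C$ and $h^2\lambda=o(|U'|)$. By (\ref{p}), $\dot p$ points towards the well, and $|\dot p|$ is comparable both to $|U'|$ and to $p^2+h^2$. This stage therefore lasts a time $O(1/h)$, and $p$ changes sign at most once. It follows that $\int\lambda|p|\,dt$ and $\int|U'|\,dt$ are $o(1)$. Again $E_s$ changes by $o(h^2)$, and the soliton comes back to $|X|=X_*$, moving inwards.

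Next we consider a crossing of the region $|X|\le X_*$ which begins with $\omega=O(h)$. Assume provisionally that $\omega\le C_*h$. Then (\ref{en}) and (\ref{mod}) give $\dot X^2/2+U=O(h^2)$. Also $-U\ge ch^{5/4}$ and $U=2V(X)+O(h)$. So the motion is monotonic, with $|\dot X|=\sqrt{-2U}\,(1+o(1))$. Let $t_n$ be the time at which $X=0$ during the $n$th crossing, and let $s=t-t_n$. Each half of the crossing lasts $(u+o(1))/2h$, and
\begin{equation}\label{kin}
|\dot X|=u-2h|s|+o(1),\qquad \int_{|s|\ge T}(P^2+h)\lambda\,dt\le Ce^{-cT}+o(1).
\end{equation}
The second bound follows on taking $X$ as the variable of integration. The term with $h$ gives $O(h^{3/8})$, and the upper corners contribute $O(h^{1/2})$ to the term with $P^2$.

To estimate $w$ we must separate the static deformation of the soliton from the radiation. Put $G=[V(X+y)-g_0-g_1y]Q$, with $g_0(X)$, $g_1(X)$ chosen so that $G$ is orthogonal to $Q'$ and $(yQ)'$. Let $f$ solve $L_+f=G$ with $f\perp yQ$. Then also $f\perp Q$, because $L_+(yQ)'=-2Q$. For a linear potential $G$ vanishes, and $V''$ is a sum of delta functions of strength $\pm h$. Consequently $G$ and $G_X$ are $O(h\lambda)$ in $L^2$, and $f$, $f_X$, $f_{XX}$ are $O(h\lambda)$ in $H^1$, even with the weight $1+|y|$. In addition $2g_1+\dot P=O(h\lambda+h\omega^2)$.

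Equations (\ref{cons}) and (\ref{en}) give
\begin{equation}\label{Wdot}
\dot W=-2\int(V'-g_1)(j-\tfrac12P\rho)\,dx=-2\langle L_-G,w_2\rangle-2\int(V'-g_1)\Im(\bar ww_y)\,dy .
\end{equation}
From (\ref{weq}) and (\ref{mod}), up to errors $O(h\lambda(h+\omega)^2)$,
\begin{align*}
\frac d{dt}\left[2\langle G,w_1\rangle+\langle G,f\rangle\right]&=2\langle L_-G,w_2\rangle+2P\langle G_X,w_1+f\rangle,\\
\frac d{dt}\,2P\langle f_X,w_2\rangle&=-2P\langle G_X,w_1+f\rangle+2P^2\langle f_{XX},w_2\rangle .
\end{align*}
The second line uses $f_X\perp Q,yQ$. Adding these quantities to $W$, we obtain a function $\mathcal W=W+O(h\lambda(h+\omega))$ with
\begin{equation}\label{nf}
\dot{\mathcal W}=-\int(2V'+\dot P)\Im(\bar ww_y)\,dy+O\left(h\lambda P^2\omega+h\lambda(h+\omega)^2+h\omega^4\right).
\end{equation}
For a suitable $C$, the quantity $Z=\mathcal W+Ch^2$ is comparable to $(h+\omega)^2$ and obeys $\dot Z\le ChZ+Ch\lambda P^2\sqrt Z$. By (\ref{kin}) and Gronwall's inequality, $\omega\le Ch$ with a constant independent of $C_*$. This justifies the provisional assumption for the whole crossing.

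We now compare the remainder $r(x,t)=e^{i\theta+iPy/2}w$ with linear waves. Let $H=-\partial_x^2+V$. For a function $z(x,t)$ bounded in $H^1$ put
\[
\tilde z=e^{-i\theta-iPy/2}z,\qquad \epsilon_z(t)=\|(i\partial_t-H)z\|_1+\|e^{-|x-X|/2}z\|_1 .
\]
While $\omega=O(h)$, Eqs.~(\ref{weq}) and (\ref{mod}) show that $(i\partial_t-H)r=e^{-|y|/2}O(h)+O(h^3)$, with both bounds in $H^1$. Therefore
\begin{equation}\label{pair}
\left|\frac d{dt}\langle z,r\rangle\right|\le C(h\epsilon_z+h^3).
\end{equation}

To control the difference $\eta=w-h\tilde z$ during a crossing, let $K=\mathcal W+\|\eta\|_1^2-\|w\|_1^2$. An exact solution of $iz_t=Hz$ satisfies $\frac d{dt}\|\tilde z\|_1^2=-\int(2V'+\dot P)\Im(\bar{\tilde z}\tilde z_y)$. We polarize this identity, include the sources of $r$ and $z$, and add (\ref{nf}). The result is
\[
\dot K=-\int(2V'+\dot P)\Im(\bar\eta\eta_y)\,dy+h^2\,O\left(\epsilon_z+(P^2+h)\lambda+h^2\right).
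\]
By (\ref{coer}), $c\|\eta\|_1^2-Ch^2(\epsilon_z+\lambda+h)\le K\le\|\eta\|_1^2+Ch^2(\lambda+h)$. For two times $t'<t''$ of the same crossing, Gronwall's inequality gives
\begin{equation}\label{gr}
\|\eta(t'')\|_1^2\le C_0\|\eta(t')\|_1^2+Ch^2\Big[h+\lambda(t')+\lambda(t'')+\epsilon_z(t'')+\int_{t'}^{t''}\!\!\big(\epsilon_z+(P^2+h)\lambda\big)dt\Big],
\end{equation}
where $C_0$ does not depend on $z$.

The emission on the floor can be computed exactly. We take a crossing from left to right, the other direction being its mirror image. For bounded $s$ we have $X\to us$ and $\dot\theta\to1+u^2/4+D$. By (\ref{weq}), a subsequence of $w/h$ converges weakly in $H^1$, for every $s$, to a bounded solution $\mathsf w$ of
\begin{equation}\label{lin}
i\mathsf w_s-L_+\mathsf w_1-iL_-\mathsf w_2=[\,Y(us+y)+a_0(s)+a_1(s)y\,]Q,\qquad Y(x)=(|x|-N/2)_+ .
\end{equation}
Here $a_0$, $a_1$ are real and bounded, $\mathsf w_1\perp Q,yQ$ and $\mathsf w_2\perp Q,Q'$.

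The homogeneous equation has the solutions $e_k^+e^{-i\Omega s}+\bar e_k^-e^{i\Omega s}$, where
\[
e_k^+=\Omega^{-1}(k+i\tanh y)^2e^{iky},\qquad e_k^-=\Omega^{-1}Q^2e^{iky}.
\]
Kaup's completeness relation \cite{Kaup} states that, up to a real linear combination of $Q'$, $(yQ)'$, $iyQ$ and $iQ$,
\begin{equation}\label{kaup}
\mathsf w=\frac1{\sqrt{2\pi}}\int(\beta e_k^++\bar\beta\bar e_k^-)\,dk,\qquad
\beta(k,s)=\frac1{\sqrt{2\pi}}\int(\bar e_k^+\mathsf w-\bar e_k^-\bar{\mathsf w})\,dy .
\end{equation}
Our orthogonality conditions remove the first three discrete modes, and $\mathsf w_2\perp Q$ fixes the coefficient of the fourth.

Direct differentiation shows that $(\bar e_k^++\bar e_k^-)Q=-\Omega^{-1}(e^{-iky}Q)''$. After two integrations by parts, only $Y''$ survives in the equation for $\beta$:
\[
i\beta_s=\Omega\beta-\frac1{\sqrt{2\pi}\,\Omega}\sum_\pm e^{-iky_\pm}Q(y_\pm),\qquad y_\pm=\pm\frac N2-us .
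\]
Hence $e^{i\Omega s}\beta$ has limits $\beta_\pm$ in $L^2(\Omega\,dk)$ as $s\to\pm\infty$. Since $\int e^{-iqy}Q\,dy=\pi\sech(\pi q/2)$,
\begin{equation}\label{g}
\beta_+-\beta_-=g(k)\equiv\frac{i\sqrt{2\pi}}{u\Omega}\cos\frac{\Omega N}{2u}\,\sech\frac{\pi(\Omega+uk)}{2u}.
\end{equation}

A free wave tends to zero locally, and its component $k$ moves to the side where $y$ has the sign of $ks$. As $s\to\pm\infty$ we may therefore replace $Q^2$ by $0$ and $\tanh y$ by $\pm\sgn k$ in the expansion (\ref{kaup}), with an error which vanishes in $H^1$. The coefficient of $iQ$ also tends to zero. Let $\mathsf r$ be the weak limit of $r/h$, and let $H_0=-\partial_x^2-D$. Returning to the laboratory frame, we have
\begin{equation}\label{asy}
\lim_{s\to\pm\infty}\|\mathsf r(s)-e^{-isH_0}\varphi_\pm\|_1=0,\qquad |\hat\varphi_\pm(q)|=|\beta_\pm(k)|,\qquad q=k+\frac u2 ,
\end{equation}
for some $\varphi_\pm\in H^1$. Since $q^2-D+1=\Omega+uk$, the relevant energy is
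\begin{equation}\label{I}
I=\int(\Omega+uk)|g|^2\,dk=\frac{\nu_c^2}{2}=I_e+I_b .
\end{equation}
Here $I_e$ is the contribution of the escaping waves, $|q|>u/2$, and $I_b$ that of the waves bound in the well, $|q|<u/2$.

These waves have to be followed over times of order $1/h$. Let $\hat\varphi$ be smooth, with compact support not containing $\pm u/2$. We construct a wave $z$, bounded in $H^1$, such that for large $|s|$
\begin{equation}\label{test}
\limsup_{h\to0}\|z-e^{-isH_0}\varphi\|_1\le C|s|^{-1/2},\qquad \epsilon_z\le C|s|^{-3/2}+\epsilon_0(t),
\end{equation}
where $\sup\epsilon_0=O(h)$ and $\int\epsilon_0\,dt=O(h^{1/2})$. For escaping waves this will hold on any interval $0\le t\le C/h$ on which $\omega=O(h)$. For bound waves it will hold from $t_n$ to the end of that crossing. The two parts of $\varphi$ are treated separately.

For the escaping part, let $\tilde V$ be the convolution of $V$ with a fixed smooth, even, compactly supported probability density. Put $\kappa=\sgn(q)\,(q^2-D-\tilde V(x))^{1/2}$ and take the WKB wave
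\[
z=\frac1{\sqrt{2\pi}}\int\hat\varphi(q)\sqrt{\frac q\kappa}\,\exp\left(i\int_0^x\kappa\,dx'-i(q^2-D)s\right)dq .
\]
Applying $H-i\partial_t$ replaces $\sqrt{q/\kappa}$ by $(V-\tilde V-\partial_x^2)\sqrt{q/\kappa}$, which is $O(h)$ in $H^1$. Thus $\epsilon_0=\|(i\partial_t-H)z\|_1$ is $O(h)$. Plancherel's theorem in time gives $\int\epsilon_0^2\,dt=O(h^2)$, so $\int\epsilon_0\,dt=O(h^{1/2})$ over a time $O(1/h)$.

The $q$-derivative of the phase is $2q(\tau-s)$, where $\tau(x,q)=\int_0^xdx'/2\kappa$. The higher derivatives are $O(|x|+|s|)$. Integration by parts shows that $z$ and $z_x$ decay faster than any power of $|x|+|s|$ wherever
\begin{equation}\label{nsp}
|s-\tau(x,q)|\ge c(|x|+|s|)\quad\text{for all } q\in\operatorname{supp}\hat\varphi .
\end{equation}
For fixed $s$, dominated convergence now gives $z\to e^{-isH_0}\varphi$ in $H^1$, and the bound on $\epsilon_0$ keeps $\|z\|_1$ bounded. Since $\dot X^2=-4V(X)+O(h)$, these waves are everywhere faster than the soliton, and $|\tau(X(t),q)|\le(1-c)|s|$. So (\ref{nsp}) holds within a distance $c|s|$ of the soliton, which proves (\ref{test}).

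For the bound part we use a maximal velocity estimate of the kind familiar in scattering theory \cite{DG}. Let $q^2-D\le-2\delta<0$ on $\operatorname{supp}\hat\varphi$. Choose $\Gamma\in C_c^\infty(-\infty,-\delta)$ equal to $1$ on $[-D,-2\delta]$, and put $z_0=e^{-isH}\Gamma(H)\varphi$. For fixed $s$, strong resolvent convergence and boundedness in $H^2$ give $z_0\to e^{-isH_0}\varphi$ in $H^1$. Define a front $\gamma(s)$ by $\gamma(0)=0$ and $\dot\gamma=(2\sqrt{D-\delta/2}-2hs)_+$. By (\ref{kin}) there is a fixed $\varepsilon>0$ with $X-\gamma\ge4\varepsilon s$ until the end of the crossing. For $x\ge\gamma$ and small $h$ we have $V\ge-\dot\gamma^2/4-3\delta/4$.

Let $\Theta$ rise from $0$ to $1$ on $[1,2]$, with $\Theta'=\chi^2$ and $\chi$ smooth. For fixed $\ell\ge1$ put $\xi=\chi((x-\gamma)/\ell)z_0$. Take $\Gamma_1\in C_c^\infty$ with $\Gamma_1\le0$ and $\Gamma_1(E)=E+\delta$ on $\operatorname{supp}\Gamma$. We use the standard bound $\|[\Gamma_1(H),\phi]\|\le C\sup(|\phi'|+|\phi''|)$, valid for any such function of $H$ and any multiplier $\phi(x)$ \cite{DG}. It gives $(H+\delta)\xi=\Gamma_1(H)\xi+O(1/\ell)$ in $L^2$. Therefore
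\[
\|\xi_x\|^2\le\tfrac14(\dot\gamma^2-\delta)\|\xi\|^2+C\|\xi\|/\ell\le\tfrac14\dot\gamma^2\|\xi\|^2+C/\ell^2 ,
\]
and
\[
\frac d{ds}\int\Theta\Big(\frac{x-\gamma}\ell\Big)|z_0|^2dx=\frac{2\Im\langle\xi,\xi_x\rangle-\dot\gamma\|\xi\|^2}{\ell}\le\frac C{\ell^2}.
\]
At $s=0$ the integral is $O(\ell^{-2})$, since $\|x\Gamma(H)\varphi\|\le C$ by the same commutator bound. We integrate up to a time $s$, choose $\ell=\varepsilon s$, and repeat the argument for $Hz_0$. This shows that the $H^2$ norm of $z_0$ on $x\ge\gamma+2\varepsilon s$ is $O(s^{-1/2})$. Cutting $z_0$ off smoothly between $\gamma+2\varepsilon s$ and $\gamma+3\varepsilon s$ produces a wave $z$ which satisfies (\ref{test}).

We can now find the energy lost in the first crossing. It begins with $\omega=o(h)$. By (\ref{kin}) and (\ref{gr}) with $z=0$, $\limsup_{h\to0}\omega(t_1-T)/h$ tends to zero as $T\to\infty$. Hence $\beta_-=0$ and $\beta_+=g$. Further, the weak limit of (\ref{Wdot}) divided by $h^2$ is $-2\int Y'(Q\mathsf w_{2y}-Q'\mathsf w_2)\,dy$, which by (\ref{lin}) equals $d\mathcal B(\mathsf w)/ds$. So $\lim W/h^2-\mathcal B(\mathsf w)$ does not depend on $s$, and letting $s\to-\infty$ shows that it is zero. The $H^1$ norms therefore converge, and $w/h\to\mathsf w$ strongly.

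Take $\varphi$ as above, with its wave $z$. We apply (\ref{gr}) from $t_1+T$ to the arrival at $X_*$, and let $h\to0$ and then $T\to\infty$. By (\ref{kin}), (\ref{asy}) and (\ref{test}), at the arrival
\[
\limsup_{h\to0}\|w/h-\tilde z\|_1\le C\|\varphi-\varphi_+\|_1 ,
\]
with $C$ independent of $\varphi$. At that time $P$ and $\epsilon_z$ are $o(1)$, so $\mathcal H(\tilde z)=\langle z,(H+1)z\rangle+o(1)$. The last product changes in time by $O(\int\epsilon_z\,dt)$, and so it tends to $\langle\varphi,(H_0+1)\varphi\rangle$. Letting $\varphi\to\varphi_+$ in $H^1$, we obtain from (\ref{bal}) and (\ref{I})
\begin{equation}\label{loss}
E_s=E_0-h^2I+o(h^2)=\tfrac12h^2\left(\nu^2-\nu_c^2\right)+o(h^2).
\end{equation}
For $\nu>\nu_c$, our analysis of the outer region now proves (i).

From here on $\nu<\nu_c$. The soliton turns back and crosses the well again, in the presence of the bound radiation. Suppose that it makes $n$ crossings within a time $O(1/h)$, with $\omega=O(h)$. Let $z$ be an escaping wave attached to the $m$th of them. We integrate (\ref{pair}) from $t=0$, where $r=o(h)$, to $t_m-T$. By (\ref{asy}) and (\ref{test}), $\langle\varphi,\varphi_-^{(m)}\rangle=0$. Thus nothing is incident in the escaping range, and in that range $\beta_+=g$ at every crossing. Integrating (\ref{pair}) forwards gives
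\begin{equation}\label{keep}
\langle z,r\rangle=h\langle\varphi,\varphi_+^{(m)}\rangle+o(h)\qquad\text{for } c/h\le t-t_m\le C/h ,
\end{equation}
as long as $\omega=O(h)$. Escaping waves attached to different crossings are orthogonal up to $o(1)$. Indeed, their product changes only by $O(h^{1/2})$, and at the later emission time one wave converges in $L^2$ while the other tends to zero locally.

At the end of the $n$th crossing, let $z$ be a sum of such waves, one for each crossing. By (\ref{coer}), $\mathcal H(w-h\tilde z)\ge-o(h^2)$, that is,
\[
\mathcal H(w)\ge2h\Re\langle(H+1)z,r\rangle-h^2\langle z,(H+1)z\rangle-o(h^2).
\]
Up to $O(h)$, the operator $H+1$ maps the escaping wave with profile $\varphi$ to that with profile $(H_0+1)\varphi$. We use (\ref{keep}) and let the profiles tend to the escaping parts of $\varphi_+^{(m)}$. Then (\ref{bal}) gives
\begin{equation}\label{lossn}
E_s\le h^2\left(\tfrac12\nu^2-nI_e+o(1)\right).
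\end{equation}

For small $D$ most of the emitted energy escapes, whatever the width. On $|k|\le\sqrt u\le1$ the ratio $\varpi(k)/\varpi(0)$ lies between two positive absolute constants. With $\sigma=k^2/u$, the interference factor in (\ref{vc}) is $\phi^2$, where $\phi(\sigma)=\cos(N/2u+N\sigma/2)$. It satisfies $\max_{[0,1]}\phi^2\le C\int_0^1\phi^2d\sigma$ with an absolute constant. For $N\ge4$ this holds because the integral is at least $1/4$. For $N\le4$ it follows from the compactness of the normalized solutions of $\phi''+N^2\phi/4=0$. Comparing the bound range $-u<k<0$ with the escaping range $0<k<\sqrt u$, where $dk\ge\frac12\sqrt u\,d\sigma$, we find $I_b\le C\sqrt u\,I_e$.

Our last condition on $D_0$ is that $C\sqrt u\le1$. Then $2I_e\ge I>\nu^2/2$, and (\ref{lossn}) gives $E_s\le-ch^2$ for every $n\ge2$. Also $E_s=O(h^2)$ by (\ref{bal}), so the soliton turns back again. By induction it makes any prescribed number of crossings, each of which takes at least $u/2h$. For every fixed $\Lambda$ we thus have
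\begin{equation}\label{fin}
\omega=O(h),\qquad |X|\le b+\tfrac12\ln(1/h)+C\qquad\text{for } 0\le t\le2\Lambda/h .
\end{equation}

During this time radiation accumulates far from the well. Every crossing to the right emits the same positive amount $h^2\int_{q>3}|g|^2dk$ in waves with $q>3$, whose speed $2\kappa$ exceeds $4$ everywhere. Given any number $A$, take $n$ so large that the first $n$ crossings emit more than $(A+1)h^2$ in this way. Then take $\Lambda\ge1$ with $t_n\le\Lambda/16h$ and $b\le\Lambda/4h$. For $\Lambda/h\le t\le2\Lambda/h$ and $x\le b+3t$, these waves satisfy (\ref{nsp}). By (\ref{keep}) and Bessel's inequality,
\begin{equation}\label{mass}
\int_{b+3t}^\infty\rho\,dx\ge Ah^2\qquad\text{for }\Lambda/h\le t\le2\Lambda/h .
\end{equation}

It remains to show that this radiation is lost for all time. The linear approximation is no longer available, and the focusing term in the momentum flux (\ref{cons}) has the wrong sign for the usual virial argument. We use instead a maximum principle for
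\[
\Phi(x,t)=\int(x'-x)_+\,\rho(x',t)\,dx' .
\]
Outside the well its Hessian is the mass-momentum tensor, a representation known from gas dynamics \cite{Serre}. By (\ref{cons}), $-2\le\Phi_x\le0$, $\Phi_{xx}=\rho$ and $\Phi_t=2\int_x^\infty j$. For $x>b$ and any constant $\sigma$,
\begin{equation}\label{hess}
(\partial_t+\sigma\partial_x)^2\Phi=|2\alpha_x-i\sigma\alpha|^2-2\rho^2-\rho_{xx}.
\end{equation}
Integrating $\Phi_t$ over the incoming stage with the help of (\ref{in}) gives $\Phi(b,0)=O(h)$.

Let $\Phi_\ell=\chi_\ell^2*\Phi$, where $\chi_\ell(x)=\ell^{-1/2}\chi_1(x/\ell)$ and $\chi_1$ is real, smooth, even and supported in $[-1,1]$, with $\|\chi_1\|=1$. For $x\ge b+\ell$ we claim that
\begin{equation}\label{sub}
(\partial_t+\sigma\partial_x)^2\Phi_\ell\ge-C\left(\frac{\mu^3}\ell+\frac\mu{\ell^3}\right),\qquad \mu=\int_{x-\ell}^{x+\ell}\rho\,dx' .
\end{equation}
To see this, center $\chi_\ell$ at $x$ and put $d=\|\chi_\ell(2\alpha_x-i\sigma\alpha)\|$. The inequality $\sup|\xi|^2\le\|\xi\|\,\|\xi_x\|$ for $\xi=\chi_\ell\alpha e^{-i\sigma x/2}$ gives
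\[
\int\chi_\ell^2\rho^2\le C\mu\,(\mu/\ell)^{1/2}\left[d+(\mu/\ell^3)^{1/2}\right].
\]
The term $\rho_{xx}$ contributes $O(\mu/\ell^3)$. Minimizing over $d$ in the smoothed Eq.~(\ref{hess}) yields (\ref{sub}).

Fix a large $T$ and $1\le\sigma\le2$. Let $\ell=T^{1/3}$ and $R=T^{2/3}$, and for $0\le t\le T$ define
\[
x_*(t)=b+\sigma t+T^{3/4}(2-t^2/T^2),\qquad \Psi=e^{(x_*(t)-x)/R},\qquad M(t)=\sup_x(\Phi_\ell-\Psi).
\]
The function $M$ is continuous and nonnegative. If $M(t)>0$, the supremum is attained at a point $x$ where $\Psi/R=-\partial_x\Phi_\ell\le2$. Hence $x\ge x_*-R\ln(2R)\ge b+\sigma t+\ell$. Since $\Phi(x)\le\Phi_\ell(x)\le\Phi(x-\ell)$, in all cases
\begin{equation}\label{sand}
\Phi(b+\sigma t+3T^{3/4},t)-e^{-T^{1/12}}\le M(t)\le\Phi(b+\sigma t,t).
\end{equation}

The point of this construction is that the field is weak near a maximum. There the second difference of $\Phi_\ell$ with step $3\ell$, which is at least $\ell\mu$, cannot exceed that of $\Psi$. So $\mu\le C\ell\Psi/R^2$. As $\Psi\le2R$ and $\ell^2=R$, the right side of (\ref{sub}) is at least $-C\Psi/R^3$. Now move the point $x$ with velocity $\dot x_*$, so that $\Psi$ stays constant. Along this curve $\Phi_\ell-\Psi$ touches $M$ from below at time $t$, and its second derivative at that time is
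\[
(\partial_t^2+2\dot x_*\partial_t\partial_x+\dot x_*^2\partial_x^2)\Phi_\ell+\ddot x_*\partial_x\Phi_\ell\ge\frac\Psi R\left(2T^{-5/4}-CT^{-4/3}\right)>0 .
\]
Therefore $M$ minus one of its chords cannot have a positive interior maximum, and $M$ is convex. If $M(T)>0$, the same curve bounds the left derivative at $T$:
\[
\dot M(T)\le\partial_t\Phi_\ell+\dot x_*\partial_x\Phi_\ell\le J(T)\equiv\int_{b+T}^\infty(|\alpha|^2+|\alpha_x|^2)\,dx .
\]
In all cases, then, $M(T)\le M(0)+TJ(T)$ and $2M(T/2)\le M(0)+M(T)$.

Put $S(\sigma,t)=\Phi(b+\sigma t,t)/t$, which is nonincreasing in $\sigma$. For $T\ge1/h$, the last two inequalities and (\ref{sand}) give
\[
S(1+3T^{-1/4},T)\le J(T)+Ch/T,\qquad S(\sigma+6T^{-1/4},T/2)\le S(\sigma,T)+Ch/T .
\]
Start from any $T\ge\Lambda/h$ and halve the time until it reaches a value $t$ in $[\Lambda/h,2\Lambda/h]$. The shifts of $\sigma$ add up to $O(h^{1/4})$ and the errors to $O(h^2)$. By (\ref{mass}),
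\begin{equation}\label{never}
Ah^2\le S(2,t)\le J(T)+Ch^2\qquad\text{for all }T\ge\Lambda/h ,
\end{equation}
with $C$ independent of $A$.

Suppose that $|X(T)|=b+\ln(1/h)$ at some $T>0$. By (\ref{fin}), $T>\Lambda/h$. At this time $E_s\ge U\ge-Ch^3$, so (\ref{bal}) gives $\omega^2\le Ch^2$. Hence $J(T)\le Ch^2$, again with $C$ independent of $A$. For large $A$ this contradicts (\ref{never}), and (ii) is proved.

Formula (\ref{osc}) makes the resonance condition of Ref.~\cite{SPK} quantitative. For a soliton of width $L$, the period in $N$ is $2\pi uL^2=4\pi L^2\sqrt D$ in unscaled units. This is the distance covered on the floor in the time $2\pi L^2$, the period of the beats between the soliton and the edge of the continuum. For $L=5.75$ that time is $207.7$, and the period of the shape oscillations reported in \cite{SPK} is $208$. In a wide well, transmission is easiest when the transit time of the floor exceeds a whole number of periods by $3/8$ of a period. The contrast decays as $N^{-1/2}$, because the first wave disperses before the second is emitted. For $\nu$ near $\nu_\infty$ the alternation therefore ends at widths of order $(\nu^2-\nu_\infty^2)^{-2}$. The transmission windows close if $\nu<\nu_\infty$, and the capture windows close if $\nu>\nu_\infty$.

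The dependence on the depth is very strong. Substituting $k=\sqrt u\,k'$ in (\ref{vc}) and using dominated convergence, we find for $u\to0$, uniformly in $N$,
\[
\frac{u^{3/2}e^{\pi/u}}{8\pi}\,\nu_c^2(N)-1-\left(1+\frac{N^2}{\pi^2}\right)^{-1/4}\cos\left(\frac Nu+\frac12\arctan\frac N\pi\right)\longrightarrow0 .
\]
The shape enters through the factor $h$ in the critical velocity $h\nu_c$, so gentler walls favor transmission, as observed in \cite{SPK}. Our proof requires a small slope. It does not cover rectangular wells or the discrete equation, and we have not estimated how small $D$ and $h$ must be.

Finally, the threshold is the same for all initial positions allowed by (\ref{init}). The only velocities of order $h$ left undecided are those within $o(h)$ of $h\nu_c(N)$. If reflection occurs in this regime, it is therefore confined to the boundaries between transmission and capture, which is where the narrow reflection windows of Ref.~\cite{SPK} were seen.

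\end{document}
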